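\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\e{{\varepsilon}}
\def\Re{\mathop{\rm Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\title{The combined effect for Schr\"odinger equations\\
without gauge invariance:\\
small data blow-up up to the Strauss exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the solution of $iu_t+\Delta u=|u|^p$ in $\R^n$ blows up in finite time
for every small multiple of a nonzero Schwartz datum if $p$ is below the Strauss exponent,
and also at the Strauss exponent if $n\le5$.
In these cases we determine the order of the lifespan for $p\ge1+2/n$.
In particular, small data global existence fails for the nonlinear term $|u|^2$ in three dimensions,
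and the logarithm of the lifespan is of order $\e^{-2}$.
The mechanism is a counterpart of the ``combined effect'' for wave equations.
\end{abstract}

\section{Introduction}

Our subject is the Cauchy problem
\begin{equation}\label{IVP}
\left\{
\begin{array}{ll}
iu_t+\Delta u=|u|^p & \mbox{in}\ \R^n\times(0,\infty),\\
u(x,0)=\e f(x), & x\in\R^n,
\end{array}
\right.
\end{equation}
where $1<p<1+4/n$, $f\not\equiv0$ is a complex-valued Schwartz function and $\e>0$ is small.
A nonzero complex coefficient in front of $|u|^p$ can be removed by multiplying $u$ by a constant.
Let $T(\e)$ be the lifespan of the $L^2$ solution. Set
\[
\gamma:=2+(n+2)p-np^2,
\]
and let $p_S(n)$, the Strauss exponent, be the positive root of $\gamma=0$.
It lies between $1+2/n$ and $1+4/n$, and $p_S(3)=2$.
We shall prove that
\begin{equation}\label{life_sub}
T(\e)\sim C\e^{-4p(p-1)/\gamma}\quad\mbox{for}\ 1+\frac2n\le p<p_S(n),\ n\ge1,
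\end{equation}
and
\begin{equation}\label{life_cri}
T(\e)\sim\exp\left(C\e^{-p(p-1)}\right)\quad\mbox{for}\ p=p_S(n),\ 1\le n\le5.
\end{equation}
The symbol $\sim$ means that the right-hand side is a lower bound for one positive constant $C$
and an upper bound for another, both independent of $\e$.
No sign or moment condition is imposed on $f$.

Strauss \cite{Strauss} proved small data global existence for $p>p_S(n)$.
Ikeda and Wakasugi \cite{IW} proved blow-up for $p\le1+2/n$ under a sign condition on $\int f\,dx$,
and the lifespan in that range was estimated by Fujiwara and Ozawa \cite{FO}
and by Ikeda and Sobajima \cite{IS}.
Ikeda and Inui \cite{II} obtained blow-up for all $p<1+4/n$,
but with data which decay slowly at infinity.
For rapidly decaying data, the gap $1+2/n<p\le p_S(n)$ has, to the best of our knowledge, remained open.

The best known instance is the term $|u|^2$ in $\R^3$.
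For $u^2$ and $\bar u^2$, small solutions are global by Hayashi and Naumkin \cite{HN}
and by Germain, Masmoudi and Shatah \cite{GMS}.
For $|u|^2$, Ginibre and Hayashi \cite{GH} obtained almost global existence,
and the question was whether the solutions are in fact global.
The estimate (\ref{life_cri}) gives a negative answer.

The closest earlier work is by Miyazaki and Sobajima \cite{MS}.
They excluded scattering in a weighted Sobolev space for $p<p_S(n)$,
and thus identified $p_S(n)$ as a threshold for scattering.
Our blow-up proof for $p<p_S(n)$ is close in spirit to their work.
What we add is the finiteness and the sharp order of the lifespan, and the critical case.

Our starting point is the paper of Morisawa, Sasaki and Takamura \cite{MST}
on $u_{tt}-u_{xx}=A|u_t|^p+B|u|^q$.
There the free wave, inserted into the first nonlinear term,
creates a wave of size $\e^p$ in a region where the free wave itself is absent.
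The second nonlinear term then drives this new wave to blow-up.
The matching lower bound is obtained by subtracting the free wave,
measuring the difference in a norm fitted to the new wave,
and estimating separately the terms which contain the free wave.
This combined effect was discovered in dimensions $n\ge2$ by Han and Zhou \cite{HZ};
see also Hidano, Wang and Yokoyama \cite{HWY}. Its lifespan is
\begin{equation}\label{wave}
C\e^{-2p(q-1)/\{2(q+1)-(n-1)p(q-1)\}}.
\end{equation}

In (\ref{IVP}) one nonlinear term plays both roles, because there are two scales,
$|x|\approx t$ and $|x|\approx\sqrt t$. The heuristic picture is as follows.
The free wave produces a non-oscillating source of size $\e^pt^{-np/2}$ on $|x|\lesssim t$.
By the time $t\approx R$, this source leaves a wave of height $\e^pR^{1-np/2}$ on $|x|\approx R$.
That wave does not disperse before the time $R^2$, long after the free wave has passed.
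It should blow up if $(\e^pR^{1-np/2})^{p-1}R^2=\e^{p(p-1)}R^{\gamma/2}$ is large.
Accordingly, (\ref{life_sub}) is the square of (\ref{wave}) with $q=p$ and with $n+1$ in place of $n$.

Section 2 collects the linear estimates, splits (\ref{life_sub}) and (\ref{life_cri}) into three theorems,
and compares them with the earlier bounds.
Sections 3, 4 and 5 treat the existence part by the scheme of \cite{MST}.
Weighted $L^\infty$ norms are replaced there by weak $L^{p+1}$ norms,
which were used for Schr\"odinger equations by Cazenave, Vega and Vilela \cite{CVV}.
Sections 6 and 7 treat the blow-up part by test functions, as in \cite{IW}.
In the critical case we test with a self-similar free solution,
an idea taken from the work on wave equations by Zhou and Han \cite{ZH}
and by Ikeda, Sobajima and Wakasa \cite{ISW}.
The additional point here is that this oscillating complex function
can be chosen with a positive real part.

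\section{Preliminaries and main results}

We write $\|\cdot\|_r$ and $\|\cdot\|_{r,\infty}$ for the norms of $L^r(\R^n)$ and of weak $L^r(\R^n)$,
and $r'$ for the conjugate exponent.
The constants in $\lesssim$ depend only on $n$, $p$ and $f$, unless a further dependence is stated.
The integral form of (\ref{IVP}) is
\begin{equation}\label{integral}
u=\e u^0+L(|u|^p),\quad u^0(t):=e^{it\Delta}f,\quad
L(F)(t):=-i\int_0^te^{i(t-s)\Delta}F(s)\,ds.
\end{equation}
Put $d(r):=n(1/2-1/r)$. We use the following standard facts; see \cite{Caz}.
\begin{itemize}
\item For $2\le r<\infty$, we have
\begin{equation}\label{disp}
\|e^{it\Delta}g\|_r\lesssim|t|^{-d(r)}\|g\|_{r'}.
\end{equation}
By real interpolation \cite{BL}, the same estimate holds from weak $L^{r'}$ to weak $L^r$ if $r>2$.
\item Call $(q,r)$ admissible if $2\le r<\infty$ and $2/q=d(r)<1$.
For admissible pairs $(q,r)$ and $(\tilde q,\tilde r)$,
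the operator $L$ maps $L^{q'}(0,T;L^{r'})$ into
$C([0,T];L^2)\cap L^{\tilde q}(0,T;L^{\tilde r})$,
with a bound independent of $T$ (Strichartz estimate).
\item For $1<p<1+4/n$, the equation (\ref{integral}) has a unique maximal solution in
\[
C([0,T(\e));L^2)\cap L^{2/d(p+1)}_{\rm loc}([0,T(\e));L^{p+1}),
\]
and $\|u(t)\|_2\to\infty$ as $t\to T(\e)$ if $T(\e)<\infty$.
This is Tsutsumi's theorem \cite{Tsutsumi}; see also Section 4.6 of \cite{Caz}.
Its proof uses the nonlinear term only through
\begin{equation}\label{Lip}
\bigl||z_1|^p-|z_2|^p\bigr|\lesssim(|z_1|^{p-1}+|z_2|^{p-1})|z_1-z_2|.
\end{equation}
\end{itemize}

From now on $1<p\le p_S(n)$. We set
\[
d:=d(p+1),\qquad\delta:=\frac{n(p-1)}2-1,\qquad\kappa:=1-pd,\qquad b:=d-\frac\kappa2.
\]
Since $(p+1)d=1+\delta$, these numbers satisfy
\begin{equation}\label{exponents}
\kappa=d-\delta=\frac{\gamma}{2(p+1)}\ge0,\quad
b=\frac{d+\delta}2,\quad
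\frac\gamma4=\frac{1-p\delta}2,\quad
0<d\le\frac1p.
\end{equation}

For $t\ge1$, the free solution is given by
\begin{equation}\label{free}
\begin{aligned}
u^0(x,t)&=(4\pi it)^{-n/2}e^{i|x|^2/4t}\,h_t\Bigl(\frac x{2t}\Bigr),\\
h_t(\xi)&:=\int e^{-iy\cdot\xi}e^{i|y|^2/4t}f(y)\,dy.
\end{aligned}
\end{equation}
The family $\{h_t\}_{t\ge1}$ is bounded in the Schwartz space, and $h_t\to\hat f$ there as $t\to\infty$.
Hence, for every $N$ and all $t\ge0$,
\begin{equation}\label{free_bound}
|u^0|+|\nabla u^0|+(1+t)\bigl|\nabla|u^0|\bigr|
\le C_N(1+t)^{-n/2}\Bigl(1+\frac{|x|}{1+t}\Bigr)^{-N}.
\end{equation}

The estimates (\ref{life_sub}) and (\ref{life_cri}) follow from the three theorems below.
In each of them $f\not\equiv0$ is a Schwartz function,
and the positive constants $c$, $C$ and $\e_j$ depend only on $n$, $p$ and $f$.

\begin{thm}\label{thm:lower}
Let $n\ge1$ and $1+2/n\le p\le p_S(n)$.
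There are $c$ and $\e_1$ such that, for $0<\e\le\e_1$,
\[
T(\e)>
\left\{
\begin{array}{ll}
c\e^{-4p(p-1)/\gamma} & \mbox{if}\ p<p_S(n),\\
\exp\left(c\e^{-p(p-1)}\right) & \mbox{if}\ p=p_S(n).
\end{array}
\right.
\]
\end{thm}

\begin{thm}\label{thm:sub}
Let $n\ge1$ and $1<p<p_S(n)$.
There are $C$ and $\e_2$ such that, for $0<\e\le\e_2$,
\[
T(\e)\le
\left\{
\begin{array}{ll}
C\e^{-4p(p-1)/\gamma} & \mbox{if}\ np\ge2,\\
C\e^{-4(p-1)/(4-p)} & \mbox{if}\ n=1\ \mbox{and}\ p<2.
\end{array}
\right.
\]
\end{thm}

\begin{thm}\label{thm:cri}
Let $1\le n\le5$ and $p=p_S(n)$.
There are $C$ and $\e_3$ such that, for $0<\e\le\e_3$,
\[
T(\e)\le\exp\left(C\e^{-p(p-1)}\right).
\]
\end{thm}

\begin{rem}
We do not prove blow-up at $p=p_S(n)$ for $n\ge6$.
The restriction $n\le5$ enters only through Proposition \ref{prop:test}.
Nor do we claim that Theorem \ref{thm:sub} is sharp for $p<1+2/n$.
\end{rem}

Let us compare the theorems with the earlier upper bounds for rapidly decaying data
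\cite{FO,IS}, which require a sign condition.
\begin{itemize}
\item For $p<1+2/n$, the earlier bound is $C\e^{-2(p-1)/\{2-n(p-1)\}}$.
Theorem \ref{thm:sub} improves it whenever $np>2$.
\item For $p=1+2/n$, the earlier bound is $\exp(C\e^{-(p-1)})$, but the true lifespan is polynomial.
It is of order $\e^{-4}$ for $|u|^2$ in $\R^2$, and of order $\e^{-12}$ for $|u|^3$ in $\R$.
\item For $1+2/n<p\le p_S(n)$, we know of no earlier upper bound.
\end{itemize}
For $n=3$ and $p=2$, almost global existence is due to \cite{GH},
and the essential novelty in that case is the upper bound.

\section{Proof of Theorem \ref{thm:lower}}

In Sections 3, 4 and 5 we assume $1+2/n\le p\le p_S(n)$, so that $\delta\ge0$ and $b>0$.
For $T\ge1$, set
\[
E:=1+\int_0^T(1+s)^{-1-\delta}ds,\qquad
D:=\left\{
\begin{array}{ll}
(1+T)^{\gamma/4} & \mbox{if}\ p<p_S(n),\\
\log(2+T) & \mbox{if}\ p=p_S(n).
\end{array}
\right.
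\]
The unknown is $U=u-\e u^0$.
We look for it in the Banach space $X$ of measurable functions on $\R^n\times[0,T]$
with finite norm
\[
\|U\|_X:=\sup_{0\le t\le T}\left\{(1+t)^b\|U(t)\|_{p+1,\infty}+E^{-1}\|U(t)\|_2\right\}.
\]
Source terms which contain the free wave are measured by
\[
[F]:=\sup_{0\le s\le T}(1+s)^{1+\delta}
\Bigl\|\Bigl(1+\frac{|x|}{1+s}\Bigr)^nF(s)\Bigr\|_2.
\]
By (\ref{free_bound}) and $n(p-1)/2=1+\delta$, we have
\begin{equation}\label{bracket}
\bigl[|u^0|^p\bigr]\lesssim1,\qquad\bigl[|u^0|^{p-1}U\bigr]\lesssim E\|U\|_X.
\end{equation}
The next two a priori estimates are proved in Sections 4 and 5.
Their constants do not depend on $T$.

\begin{prop}\label{prop:free}
We have
\[
\|L(F)\|_X\lesssim(1+T)^{\kappa/2}[F]\qquad\mbox{and}\qquad\|L(|u^0|^p)\|_X\lesssim1.
\]
\end{prop}

\begin{prop}\label{prop:nonlinear}
Let $U,V\in X$ and $|F|\le|V|^{p-1}|U|$.
Then $F\in L^{q'}(0,T;L^{r'})$ for an admissible pair $(q,r)$, and
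\[
\|L(F)\|_X\lesssim D\|V\|_X^{p-1}\|U\|_X.
\]
\end{prop}

\noindent{\bf The convergence of the iteration.}
Define
\[
U_1:=0,\qquad U_{j+1}:={\cal N}(U_j),\qquad{\cal N}(U):=L(|\e u^0+U|^p).
\]
Proposition \ref{prop:free} gives $\|{\cal N}(0)\|_X\le C_0\e^p$.
Let $\|U\|_X,\|V\|_X\le2C_0\e^p$. By (\ref{Lip}),
\[
\bigl||\e u^0+U|^p-|\e u^0+V|^p\bigr|
\lesssim\left(\e^{p-1}|u^0|^{p-1}+|U|^{p-1}+|V|^{p-1}\right)|U-V|.
\]
So the difference of the two nonlinear terms is a sum of three functions,
each dominated by one term on the right.
We apply (\ref{bracket}) and Proposition \ref{prop:free} to the first,
and Proposition \ref{prop:nonlinear} to the others. This yields
\begin{equation}\label{contraction}
\|{\cal N}(U)-{\cal N}(V)\|_X
\le C_1\left\{\e^{p-1}E(1+T)^{\kappa/2}+\e^{p(p-1)}D\right\}\|U-V\|_X.
\end{equation}
Assume that
\begin{equation}\label{condition}
C_1\e^{p(p-1)}D\le\frac14.
\end{equation}
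If $p=p_S(n)$, then $\kappa=0$ and $\delta>0$,
so the first term in the braces is $O(\e^{p-1})$.
If $p<p_S(n)$, then $(1+T)^{\kappa/2}=D^{1/(p+1)}$ and $E\lesssim\log(1/\e)$,
so that term is $O(\e^{(p-1)/(p+1)}\log(1/\e))$.
In both cases the Lipschitz constant in (\ref{contraction}) is at most $1/2$ for small $\e$.
Thus $\{U_j\}$ stays in the ball $\|U\|_X\le2C_0\e^p$ and converges to a fixed point $U$ of ${\cal N}$.

\medskip
\noindent{\bf End of the proof.}
The function $u=\e u^0+U$ solves (\ref{integral}) on $[0,T]$.
By (\ref{bracket}) and Proposition \ref{prop:nonlinear},
$|u|^p$ belongs to $L^1(0,T;L^2)+L^{q'}(0,T;L^{r'})$.
The Strichartz estimate therefore puts $u$ in the uniqueness class of Section 2.
Hence $T(\e)>T$ whenever (\ref{condition}) holds, which is the assertion.
For later use, we record that in the case $p=p_S(n)$
\begin{equation}\label{L2close}
\|u(t)-\e u^0(t)\|_2\lesssim\e^p\qquad\mbox{for}\ 0\le t\le\exp\left(c\e^{-p(p-1)}\right).
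\end{equation}
\hfill$\Box$

\section{Proof of Proposition \ref{prop:free}}

Let $[F]\le1$. H\"older's inequality and (\ref{exponents}) give
\begin{equation}\label{Fr}
\|F(s)\|_{r'}\lesssim(1+s)^{-1-\delta+d(r)}=(1+s)^{-1+\kappa+d(r)-d}
\end{equation}
for $2\le r<\infty$. The case $r=2$ yields $\|L(F)(t)\|_2\lesssim E$.
Since $b-d+\kappa=\kappa/2$, the first inequality of the proposition follows once we show
\begin{equation}\label{weak}
\|L(F)(t)\|_{p+1,\infty}\lesssim(1+t)^{\kappa-d}.
\end{equation}
By (\ref{disp}) and (\ref{Fr}) with $r=p+1$,
\[
\|L(F)(t)\|_{p+1}\lesssim\int_0^t(t-s)^{-d}(1+s)^{-1+\kappa}ds.
\]
This proves (\ref{weak}) if $\kappa>0$, and also if $t\le1$.

Let $\kappa=0$ and $t\ge1$. Here the last integral loses a logarithm, which we avoid as follows.
Fix a small $\sigma>0$ and $r_0,r_1\in(2,\infty)$ with $d(r_0)=d-\sigma$ and $d(r_1)=d+\sigma<1$.
For $\lambda>0$, write $L(F)(t)=g_0+g_1$,
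where $g_1$ is the part of the time integral over $0\le s\le\min\{\lambda,1\}t$.
If $\lambda\ge1$, then $g_0=0$. By (\ref{disp}) and (\ref{Fr}),
\begin{align*}
\|g_1\|_{r_1}&\lesssim t^{-d}\int_0^{\min\{\lambda,1\}}(1-s)^{-d-\sigma}s^{-1+\sigma}ds
\lesssim t^{-d}\lambda^{\sigma},\\
\|g_0\|_{r_0}&\lesssim t^{-d}\int_{\min\{\lambda,1\}}^1(1-s)^{-d+\sigma}s^{-1-\sigma}ds
\lesssim t^{-d}\lambda^{-\sigma}.
\end{align*}
With $\mu=\lambda^{-2\sigma}$, we obtain
$\|g_0\|_{r_0}+\mu\|g_1\|_{r_1}\lesssim t^{-d}\mu^{1/2}$ for every $\mu>0$.
So $L(F)(t)$ has norm $O(t^{-d})$ in the real interpolation space $(L^{r_0},L^{r_1})_{1/2,\infty}$.
This space is weak $L^{p+1}$ by \cite{BL}, because $1/r_0+1/r_1=2/(p+1)$.
Thus (\ref{weak}) holds.

We turn to the second inequality. Let $F=|u^0|^p$, so that $[F]\lesssim1$.
In view of the above, it remains to prove
$\|L(F)(t)\|_{p+1}\lesssim t^{-b}$ for $\kappa>0$ and $t\ge4$.
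The times $s\le\sqrt t$ contribute at most a constant multiple of
\[
t^{-d}\int_0^{\sqrt t}(1+s)^{-1+\kappa}ds\lesssim t^{-d+\kappa/2}=t^{-b}.
\]
For $s\ge\sqrt t$ we use the fact that $F$ does not oscillate.
By (\ref{free_bound}), we have $\|F(s)\|_2\lesssim s^{-1-\delta}$ and $\|\nabla F(s)\|_2\lesssim s^{-2-\delta}$.
As $0<d<\min\{1,n/2\}$, the Sobolev embedding $\dot H^d\subset L^{p+1}$ yields
\[
\|e^{i(t-s)\Delta}F(s)\|_{p+1}\lesssim\|F(s)\|_2^{1-d}\|\nabla F(s)\|_2^d\lesssim s^{-1-\delta-d}.
\]
The integral of the last quantity over $s\ge\sqrt t$ is $O(t^{-(\delta+d)/2})=O(t^{-b})$.
\hfill$\Box$

\section{Proof of Proposition \ref{prop:nonlinear}}

We may assume $\|U\|_X=\|V\|_X=1$.
H\"older's inequality in weak spaces gives $\|F(s)\|_{(p+1)',\infty}\lesssim(1+s)^{-pb}$.
By (\ref{exponents}),
\[
pb=1-\frac{(p+2)\kappa}2\qquad\mbox{and}\qquad1-d-pb=\frac\gamma4-b.
\]
In particular $pb\le1$, with equality only for $p=p_S(n)$.
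The weak form of (\ref{disp}) now yields
\[
\|L(F)(t)\|_{p+1,\infty}\lesssim\int_0^t(t-s)^{-d}(1+s)^{-pb}ds\lesssim D(1+t)^{-b}.
\]

For the $L^2$ norm, take $\theta\in(0,1)$ close to $1$ and define $\ell$ and $r$ by
\[
\frac1\ell=\frac{1-\theta}2+\frac\theta{p+1},\qquad r'=\frac\ell p.
\]
Then $r$ is close to $p+1$, and $d(r)=1+\delta-p\theta d$.
So we can fix $\theta$ such that $p(1-\theta)<1$ and the pair $(q,r)$ with $q=2/d(r)$ is admissible.
By interpolation,
\[
\|U(s)\|_\ell\lesssim\|U(s)\|_2^{1-\theta}\|U(s)\|_{p+1,\infty}^\theta
\le E^{1-\theta}(1+s)^{-\theta b},
\]
and the same holds for $V$. Therefore $\|F(s)\|_{r'}\lesssim E(1+s)^{-p\theta b}$.
Using (\ref{exponents}), we compute
\[
\frac1{q'}-p\theta b=\frac{1-\delta-p\theta\delta}2
=\frac\gamma4-\frac\delta2\{1-p(1-\theta)\}.
\]
This number is at most $\gamma/4$, and it is negative if $\gamma=0$.
Hence the norm of $(1+s)^{-p\theta b}$ in $L^{q'}(0,T)$ is $O(D)$.
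The Strichartz estimate gives $\|L(F)(t)\|_2\lesssim ED$, as required.
\hfill$\Box$

\section{Proofs of Theorem \ref{thm:sub} and Theorem \ref{thm:cri}}

Put $P:=i\partial_t+\Delta$.
Let $\Phi$ be a $C^2$ function whose support in $x$ lies in a fixed compact set.
The solution satisfies (\ref{IVP}) in the sense of distributions, and so, for $0\le t_1<t_2<T(\e)$,
\begin{equation}\label{identity}
i\left[\int u\,\overline\Phi\,dx\right]_{t=t_1}^{t=t_2}
=\int_{t_1}^{t_2}\!\!\int\left(|u|^p\,\overline\Phi-u\,\overline{P\Phi}\right)dxdt.
\end{equation}
If $\Phi$ is compactly supported in $\R^n\times[0,T(\e))$, it follows that
\begin{equation}\label{tested}
\iint|u|^p\Re\Phi\,dxdt\le\iint|u||P\Phi|\,dxdt+\e\|f\|_1\|\Phi(0)\|_\infty.
\end{equation}
Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,3/4]$ and $\chi=0$ on $[1,\infty)$.

Both proofs involve a large constant $K\ge1$, and $\e$ is taken small depending on $K$.
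The constants in $\lesssim$ and $\gtrsim$ do not depend on $K$.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:sub}.}
We first check that the free wave dominates for a long time.
Here $\kappa>0$ and $pd=1-\kappa$.
If $\|v(s)\|_{p+1},\|w(s)\|_{p+1}\le(1+s)^{-d}$ on $[0,t]$, then (\ref{disp}) gives
\[
\|L(|v|^{p-1}|w|)(t)\|_{p+1}\lesssim(1+t)^{\kappa-d}.
\]
By (\ref{Lip}), the right-hand side of (\ref{integral}) is therefore a contraction
on a ball of radius $O(\e)$ for the norm $\sup_{0\le t\le R}(1+t)^d\|u(t)\|_{p+1}$,
provided that $\e^{p-1}(1+R)^\kappa$ is small.
This is the argument of \cite{Strauss}.
The fixed point is the $L^2$ solution by the Strichartz estimate, and
\begin{equation}\label{close}
\|u(t)-\e u^0(t)\|_{p+1}\lesssim\e^p(1+t)^{\kappa-d}\qquad\mbox{for}\ 0\le t\le R.
\end{equation}

Now set
\[
\omega:=n+1-\frac{np}2=\kappa+\frac n{p+1},\qquad
\nu:=\max\left\{\frac{2p(p-1)}\gamma,\ \frac{p-1}\omega\right\},
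\]
and $R:=K\e^{-\nu}$.
The first entry attains the maximum exactly when $np\ge2$,
so it suffices to prove $T(\e)\le4R^2$ for a suitable $K$.
Since $2p\kappa/\gamma=p/(p+1)$ and $\kappa<\omega$, we have $\nu\kappa<p-1$.
Thus $\e^{p-1}R^\kappa\to0$ as $\e\to0$, and (\ref{close}) is available.

Choose $a\ge1$ such that $\hat f\not\equiv0$ on $\{|\xi|<a/2\}$.
By (\ref{free}), for large $t$,
\[
\|u^0(t)\|_{L^p(|x|\le at)}\gtrsim t^{n/p-n/2}.
\]
By (\ref{close}) and H\"older's inequality, for $1\le t\le R$,
\[
\|u(t)-\e u^0(t)\|_{L^p(|x|\le at)}\lesssim\e^pR^\kappa t^{n/p-n/2}.
\]
For small $\e$ the free wave is therefore the main term, and
\begin{equation}\label{first_step}
\int_{R/(2a)}^{R/a}\int_{|x|\le R}|u|^p\,dxdt\gtrsim\e^pR^\omega.
\end{equation}

Suppose that $T(\e)>4R^2$. We apply (\ref{tested}) to
\[
\Phi:=\chi\Bigl(\frac{t+|x|^2}{4R^2}\Bigr)^{2p'},
\]
which satisfies $|P\Phi|\lesssim R^{-2}\Phi^{1/p}$.
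For $I:=\iint|u|^p\Phi\,dxdt$, H\"older's inequality gives
$I\lesssim R^{-2+(n+2)/p'}I^{1/p}+\e$, and hence $I\lesssim R^{n+2-2p'}+\e$.
We have $\Phi=1$ on the domain of integration in (\ref{first_step}),
and $\omega-(n+2-2p')=\gamma/\{2(p-1)\}$. Consequently
\[
1\lesssim\e^{-p}R^{-\gamma/\{2(p-1)\}}+\e^{1-p}R^{-\omega}
\le K^{-\gamma/\{2(p-1)\}}+K^{-\omega}.
\]
This is false for large $K$.
\hfill$\Box$

\medskip
In the rest of the paper $p=p_S(n)$, that is, $n/2=(p+1)/\{p(p-1)\}$. Set
\[
\alpha:=\frac1{p(p-1)},\qquad\beta:=\frac1{p-1},\qquad\rho:=(1+t+|x|^2)^{1/2},
\]
and note that
\begin{equation}\label{alphabeta}
\alpha+\beta=\frac n2,\qquad\beta-\alpha=\frac1p,\qquad\frac{np}2=1+2\beta.
\end{equation}
The following test function is constructed in Section 7.

\begin{prop}\label{prop:test}
Let $1\le n\le5$. There is a smooth solution $\Psi$ of $P\Psi=0$ in $\R^n\times[0,\infty)$ such that
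\[
\rho^{-2\alpha}\lesssim\Re\Psi\le|\Psi|\lesssim\rho^{-2\alpha},\qquad
|\nabla\Psi|\lesssim(1+t)^{-1/p'}\rho^{1-2\beta}.
\]
\end{prop}

\noindent{\bf Proof of Theorem \ref{thm:cri}.}
Set $\Lambda:=K\e^{-p(p-1)}$ and suppose that $T(\e)>e^\Lambda$.
We shall estimate
\[
J:=\iint|u|^p\rho^{-2\alpha}\eta\,dxdt,\qquad\mbox{where}\quad
\eta:=\chi\Bigl(\frac{\log\rho^2}\Lambda\Bigr)^{2p'},
\]
from above and from below.
The function $\eta$ is supported in $\{\rho^2\le e^\Lambda\}$, so $J$ is finite.

\medskip
\noindent{\it Step 1: the upper bound.}
We have
\[
|\eta_t|+|\Delta\eta|+\rho^{-1}|\nabla\eta|\lesssim\Lambda^{-1}\rho^{-2}\eta^{1/p}.
\]
Also $\rho^{-2\alpha-2}=\rho^{-2/p'}\rho^{-2\beta}\le(1+t)^{-1/p'}\rho^{-2\beta}$ by (\ref{alphabeta}).
For $\Phi:=\eta\Psi$, Proposition \ref{prop:test} thus gives
\[
|P\Phi|=|\Psi P\eta+2\nabla\Psi\cdot\nabla\eta|
\lesssim\Lambda^{-1}\eta^{1/p}(1+t)^{-1/p'}\rho^{-2\beta}.
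\]
By (\ref{alphabeta}), $(2\alpha/p-2\beta)p'=-2\alpha-2\beta=-n$.
So H\"older's inequality yields
\[
\iint|u||P\Phi|\,dxdt\lesssim\Lambda^{-1}J^{1/p}
\left(\iint_{\rho^2\le e^\Lambda}\frac{dxdt}{(1+t)\rho^n}\right)^{1/p'}
\lesssim\Lambda^{2/p'-1}J^{1/p}.
\]
The left-hand side of (\ref{tested}) is bounded below by a positive multiple of $J$. Hence
\begin{equation}\label{Jupper}
J\lesssim\Lambda^{2-p'}+\e\lesssim\Lambda.
\end{equation}

\medskip
\noindent{\it Step 2: the free wave survives.}
The estimate (\ref{L2close}) does not cover the whole time range that we need,
so we extend its main consequence by means of (\ref{Jupper}). Put
\[
R:=e^{\Lambda/4},\qquad t_1:=\e^{-p(p^2-p+2)},\qquad t_2:=\sqrt R,
\]
and
\[
\zeta(x):=\chi\Bigl(\frac{|x|^2}{R^2}\Bigr),\qquad
H(t):=\int u\,\overline{u^0}\,\zeta\,dx.
\]
For small $\e$, we have $t_1<t_2$, and $\eta=1$ on $\{|x|\le R,\ t\le t_2\}$.
Moreover (\ref{L2close}) applies at $t=t_1$, and $t_1/R\to0$ as $\e\to0$.
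With (\ref{free_bound}) and $\|u^0(t_1)\|_2=\|f\|_2$, this gives
\[
H(t_1)=\e\left(\|f\|_2^2+o(1)\right)\qquad\mbox{as}\ \e\to0.
\]
Let $t_1\le t\le t_2$. By (\ref{free_bound}) and (\ref{alphabeta}),
\[
|u^0|\rho^{2\alpha}\lesssim t^{2\alpha-n/2}=t^{-1/p}.
\]
The function $P(\zeta u^0)=2\nabla\zeta\cdot\nabla u^0+u^0\Delta\zeta$
is supported in $R/2\le|x|\le R$.
By (\ref{free_bound}) and $t\le\sqrt R$, it is $O(R^{-N})$ for every $N$.
We apply (\ref{identity}) to $\Phi=\zeta u^0$, and use H\"older's inequality and (\ref{Jupper}). Then
\[
|H(t)-H(t_1)|\lesssim t_1^{-1/p}J+R^{-1}J^{1/p}\lesssim K\e^2+\Lambda e^{-\Lambda/4}.
\]
The right-hand side is $o(\e)$. For small $\e$, we conclude that
\begin{equation}\label{survive}
|H(t)|\ge\frac\e2\|f\|_2^2\qquad\mbox{for}\ t_1\le t\le t_2.
\end{equation}

\medskip
\noindent{\it Step 3: the lower bound.}
For $t\ge1$, (\ref{free_bound}) and (\ref{alphabeta}) give
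\[
\left(\int|u^0|^{p'}\rho^{2\alpha(p'-1)}dx\right)^{p-1}
\lesssim t^{-np/2+2\alpha+n(p-1)}=t^{np/2-2\beta}=t.
\]
Hence (\ref{survive}) and H\"older's inequality imply
\[
\e^p\lesssim t\int_{|x|\le R}|u|^p\rho^{-2\alpha}dx\qquad\mbox{for}\ t_1\le t\le t_2.
\]
We divide by $t$ and integrate. For small $\e$, this yields
\[
J\gtrsim\e^p\log\frac{t_2}{t_1}\gtrsim\e^p\Lambda.
\]
Together with the first inequality in (\ref{Jupper}), we arrive at
\[
1\lesssim\e^{-p}\Lambda^{-1/(p-1)}+\e^{1-p}\Lambda^{-1}
=K^{-1/(p-1)}+K^{-1}\e^{(p-1)^2}.
\]
This is false for large $K$. Therefore $T(\e)\le e^\Lambda$.
\hfill$\Box$

\section{Proof of Proposition \ref{prop:test}}

For $y\ge0$, define
\[
M(y):=\int_0^1s^{\alpha-1}(1-s)^{\beta-1}e^{isy}ds.
\]
This is a constant multiple of Kummer's function ${}_1F_1(\alpha;n/2;iy)$.
The $s$-derivative of $s^\alpha(1-s)^\beta e^{isy}$ has integral zero over $(0,1)$.
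As $\alpha+\beta=n/2$, this reads
\[
yM''+\Bigl(\frac n2-iy\Bigr)M'-i\alpha M=0.
\]
It follows that, for every real $\varphi$, the smooth function
\[
\Psi(x,t):=e^{-i\varphi}(1+t)^{-\alpha}M(y),\qquad y=\frac{|x|^2}{4(1+t)},
\]
satisfies $P\Psi=0$.

For $y>0$, we move the path of integration to the vertical half-lines issuing from $0$ and $1$:
\begin{equation}\label{contour}
\begin{aligned}
M(y)={}&e^{i\pi\alpha/2}\int_0^\infty s^{\alpha-1}(1-is)^{\beta-1}e^{-sy}ds\\
&+e^{iy-i\pi\beta/2}\int_0^\infty s^{\beta-1}(1+is)^{\alpha-1}e^{-sy}ds.
\end{aligned}
\end{equation}
The same formula with $\alpha+1$ in place of $\alpha$ represents $-iM'(y)$.
Since $\alpha<\beta<\alpha+1$, we obtain
\begin{equation}\label{asymptotic}
\lim_{y\to\infty}y^\alpha M(y)=\Gamma(\alpha)e^{i\pi\alpha/2},\qquad
|M'(y)|\lesssim(1+y)^{-\beta}.
\end{equation}
Now $1+y$ is comparable to $\rho^2/(1+t)$, and $\beta-\alpha-1=-1/p'$.
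So (\ref{asymptotic}) gives the upper bounds for $|\Psi|$ and $|\nabla\Psi|$.
It remains to find $\varphi$ such that
\begin{equation}\label{positive}
\Re\left(e^{-i\varphi}M(y)\right)\gtrsim(1+y)^{-\alpha}\qquad\mbox{for}\ y\ge0.
\end{equation}

\medskip
\noindent{\bf The case $2\le n\le5$.}
Here $8/5<p<3$, because $p_S(5)=(7+\sqrt{89})/10$ and $p_S(2)=1+\sqrt2$.
Put $k:=|1-\beta|=|p-2|/(p-1)$.
We have $k\le2/3$ if $p\le2$, and $k\le1/2$ if $p\ge2$.
In both cases $k^2<1/p$. Choose
\[
\varphi:=\frac\pi2(\alpha+1-\beta)=\frac\pi{2p'}.
\]
For $s>0$, define $\psi\in(0,\pi/2)$ by $s=\cot\psi$. Then
\[
e^{-i\varphi}e^{i\pi\alpha/2}(1-is)^{\beta-1}=(1+s^2)^{(\beta-1)/2}e^{-i(1-\beta)\psi}
\]
and
\[
s^{\beta-1}|1+is|^{\alpha-1}=s^{\alpha-1}(1+s^2)^{(\beta-1)/2}(\cos\psi)^{1/p}.
\]
Thus (\ref{contour}) yields, for $y>0$,
\[
\Re\left(e^{-i\varphi}M(y)\right)\ge\int_0^\infty s^{\alpha-1}(1+s^2)^{(\beta-1)/2}
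\left\{\cos k\psi-(\cos\psi)^{1/p}\right\}e^{-sy}ds.
\]
On $|\psi|<\pi/2$, the function $-\log\cos\psi$ is a power series in $\psi^2$
with nonnegative coefficients and no constant term. Since $k<1$, it follows that
\[
\cos k\psi\ge(\cos\psi)^{k^2}>(\cos\psi)^{1/p}\qquad\mbox{for}\ 0<\psi<\frac\pi2.
\]
Hence $\Re(e^{-i\varphi}M(y))>0$ for $y>0$.
The value at $y=0$ is $M(0)\cos\varphi>0$. By (\ref{asymptotic}),
\[
\lim_{y\to\infty}y^\alpha\Re\left(e^{-i\varphi}M(y)\right)=\Gamma(\alpha)\cos\frac{\pi k}2>0.
\]
By continuity, these three facts prove (\ref{positive}).

\medskip
\noindent{\bf The case $n=1$.}
Now $p=(3+\sqrt{17})/2$, so that $0.109<\alpha<0.11$ and $0.39<\beta<0.391$.
We choose $\varphi=0$.
For $0\le y\le3$, the inequality $\cos sy\ge1-s^2y^2/2$ and $\alpha+\beta=1/2$ give
\[
\Re M(y)\ge M(0)\Bigl\{1-\frac23\alpha(\alpha+1)y^2\Bigr\}\ge\frac{M(0)}4.
\]
Let $y\ge3$. In the first term of (\ref{contour}), the integrand together with its prefactor has the argument
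\[
\frac{\pi\alpha}2+(1-\beta)\arctan s\in\Bigl(0,\frac\pi2\Bigr).
\]
We may therefore discard $s>1/y$ in bounding the real part from below.
For $s\le1/y\le1/3$, this argument is less than $0.38$, so its cosine exceeds $0.92$.
In the same range $|1-is|^{\beta-1}>0.94$ and $e^{-sy}\ge e^{-1}$.
The real part of the first term is thus at least
\[
\frac{0.92\times0.94}{e\alpha}\,y^{-\alpha}>2.8\,y^{-\alpha}.
\]
The modulus of the second term is at most
$\Gamma(\beta)y^{-\beta}\le\beta^{-1}y^{-\alpha}<2.6\,y^{-\alpha}$.
Hence $\Re M(y)\ge0.2\,y^{-\alpha}$ for $y\ge3$, and (\ref{positive}) follows.
\hfill$\Box$

\end{document}
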